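\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\p}{\mathfrak p}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{The primitive ideals of $L^1(G)$ for amenable Lie groups}
\author{Claude}
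\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnote{keywords: amenable Lie group, group algebra, primitive ideal, prime ideal, retract -- 2020 Mathematics Subject Classification: 43A20, 22D15, 22E27}
Let $G$ be a connected amenable Lie group. We determine the primitive ideals of the Banach algebra $L^1(G)$. They correspond bijectively to pairs formed by the kernel $P$ of an irreducible unitary representation and a point of an explicit convex polytope attached to $P$. This was known for exponential solvable groups; here $G$ need not be solvable or of type I. As an application, we characterise the simply connected amenable Lie groups for which every closed prime ideal of $L^1(G)$ is primitive. For every connected group of polynomial growth, each closed prime ideal turns out to be the kernel of an irreducible unitary representation.
\end{abstract}

\section{Introduction}

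For a connected solvable Lie group $G$, the primitive ideals of $C^*(G)$ were determined by L.~Pukanszky \cite{Pu}. The corresponding problem for $L^1(G)$ is of a different nature, because a simple $L^1(G)$-module need not come from a unitary representation. D.~Poguntke solved it in 1983 for exponential groups \cite{Po1}: the simple modules arise from unitary representations by twisting with certain non-unitary characters. His method uses the locally closed orbits and connected stabilisers of these groups. Both properties can fail for general solvable groups, and to our knowledge the problem has remained open for them.

In this paper we determine the primitive ideals of $L^1(G)$ for all connected amenable Lie groups. We show that each of them is obtained from the kernel $P$ of an irreducible unitary representation by twisting with a positive character $e^\lambda$, and we find exactly which $\lambda$ occur and when two twists agree. Our tool is the retract theorem of Y.-F.~Lin, J.~Ludwig and C.~Molitor-Braun \cite{LLM}, which produces Schwartz functions on a nilpotent group with prescribed Fourier transform along a locally closed orbit. We first enlarge $G$ by a torus, so that the orbits in the dual of the nilradical become locally closed. We then use retracts that are semi-invariant under this torus to build a projection $p$ and a family of invertible elements in the corner defined by $p$. The corner is a completion of a twisted convolution algebra of an abelian group, and its ideals can be analysed directly.

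The same reduction applies to closed prime ideals, hence to the kernels of bounded topologically irreducible representations on Banach spaces. We find a necessary and sufficient condition for all of them to be kernels of unitary irreducible representations. It holds for the connected groups of polynomial growth, and for the simply connected Lie groups that are symmetric or $*$-regular.

For connected nilpotent Lie groups, this statement on prime ideals is due to Ludwig \cite{Lu}. Prime ideals under compact group actions on such groups were studied by Poguntke \cite{Po2} and by R.~Lahiani and Molitor-Braun \cite{LaM}. The bounded irreducible representations of exponential groups were analysed by Ludwig and Molitor-Braun \cite{LuM}; see \cite{Un} for the related theory of $*$-regularity. In \cite{LLM} the invariant prime ideals of the nilradical are found when the orbits are locally closed, and this is proposed as a starting point for a Mackey analysis. The ideals of the ambient group are not treated there. We borrow from \cite{Po1} the idea of passing to a weighted algebra on an abelian group, as well as the expected growth rate of the weight. The reduction to the centre of a multiplier is modelled on the $C^*$-theory of P.~Green \cite{Gr}. We do not classify the simple modules themselves.

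Section 2 collects the structure theory and the results on retracts that we need. The main theorem is stated in Section 3 and proved, in six steps, in Section 4. Section 5 contains the application to prime ideals.

\section{Notations and generalities}

Unless otherwise stated, $G$ is a connected, simply connected, amenable Lie group. Thus $G=R\rtimes K$, where $R$ is the radical and $K$ is compact semisimple. Let $N$ be the nilradical and let $A=R/N=G/KN$, a vector group. Functions on $A$ are also regarded as functions on $G$. Prime ideals are proper, and a \emph{primitive} ideal is the annihilator of an algebraically simple module. We write $\mathrm{Prim}^*(G)$ for the set of kernels in $L^1(G)$ of irreducible unitary representations.

\subsection{The real shadow}

The following is a form of the semisimple splitting of L.~Auslander and L.~Green \cite{AG}. Let $\mathfrak c$ be a Cartan subalgebra of the centraliser of $\mathfrak k$ in $\mathfrak r$, so that $\mathfrak r=\mathfrak c+\n$. For $Y\in\mathfrak c$, let $E_Y$ act by $i\,\mathrm{Im}\,\mu(Y)$ on the generalised weight space of $\mathfrak c$ in $\mathfrak g_\C$ of weight $\mu$. The $E_Y$ are commuting derivations which vanish on $\mathfrak c+\mathfrak k$ and take values in $\n$. Moreover $E_Y$ depends only on the class $a\in A$ of $Y$. The automorphisms $t(a)=\exp E_Y$ form a group whose closure is a torus $T$. Put
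\[
\widetilde G=G\rtimes T,\qquad C=K\times T,\qquad S=\{r\,t(r)^{-1};\ r\in R\}.
\]
Then $S$ is a closed normal subgroup of $\widetilde G$ containing $N$, the roots of $\s$ are real, and
\[
\widetilde G=S\rtimes C,\qquad S/N=A,\qquad \widetilde G/N=A\times C .
\]
Choose a linear section $a\mapsto Y_a$ of $\s\to A$ with values in $\{Y-E_Y;\ Y\in\mathfrak c\}$. The $Y_a$ are fixed by $C$. Let $D_a$ be the semisimple part of $\ad Y_a$ on $\s$. The $D_a$ depend linearly on $a$, commute with each other and with $C$, and annihilate every $Y_b$.

\subsection{Orbits}

\begin{lemma}\label{orbits}
Every $\widetilde G$-orbit $\Omega\subset\n^*$ is locally closed. It contains a point $l$ with the following properties.
\begin{enumerate}
\item The stabiliser of $N\cdot l$ in $A\times C$ is a product $W\times L$ of a linear subspace and a closed subgroup.
\item The point $l$ is fixed by $L$ and by $\exp D_W$.
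\item There is a linear map $w\mapsto X_w$ from $W$ to the stabiliser $\s(l)$ such that $X_w$ lies over $w$, is fixed by $L$ and is annihilated by $D_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the identity component of the real Zariski closure of $\Ad S$ in $GL(\n)$. It is triangular, and $\Sigma/\Ad N$ is a vector group centralised by $C$. The orbits of $C\Sigma$ are semi-algebraic, hence locally closed. The set $N\cdot l$ is algebraic, so its stabiliser in $GL(\n)$ is algebraic too. By the Jordan decomposition, if this stabiliser contains $ks$ with $k\in C$ and $s\in\Sigma$, then modulo $\Ad N$ it contains $k$ and the one-parameter group through $s$. This gives (1). It also shows that $(C\Sigma\cdot l)/N$ is the product of $C/L$ and a vector space. In it, $\Omega/N=C/L\times A/W$ is closed, so $\Omega$ is locally closed.

Again by the Jordan decomposition, $\exp D_W$ stabilises $N\cdot l$. The Zariski closure of $L\exp D_W$ is reductive, so by Mostow's conjugacy theorem it fixes a point of $N\cdot l$. We take this point as $l$. Finally, the equivariant surjection $\s(l)\to W$ splits by complete reducibility, which gives (3).
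\end{proof}

Fix a complement $W'$ of $W$ in $A$. For $a=w+a'$ with $w\in W$ and $a'\in W'$, put $c(a)=\exp Y_w\exp Y_{a'}$. Let
\[
\rho(w)=\tfrac14\sum|\mu|,\qquad w\in W,
\]
where $\mu$ runs through the eigenvalues of $\ad X_w$ on $\n/\n(l)$, counted with multiplicity.

\subsection{Representations and intertwining operators}

Take a complete flag of $\Sigma$-invariant ideals $\n_j$ of $\n$, and let $\p$ be the associated Vergne polarisation at $l$. Let $\chi_l$ be the corresponding character of $\exp\p$ and $\pi=\operatorname{ind}\chi_l$. A Malcev basis of eigenvectors of $D_W$, adapted to the subalgebras $\p+\n_j$, realises $\pi$ on $\cH=L^2(\R^d)$ with $\cH^\infty=\cS(\R^d)$. Let $\alpha_1,\dots,\alpha_d\in W^*$ be the weights of this basis. Since $\p/\n(l)$ is dual to $\n/\p$, we have $\rho=\frac12\sum|\alpha_i|$.

The identity component of the stabiliser $\Sigma(l)$ preserves $\p$ and acts unitarily by
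\[
\Theta(s)\varphi=\det(s|_{\n/\p})^{-1/2}\,\varphi\circ s^{-1}.
\]
Thus $\Theta(s)\pi(n)\Theta(s)^{-1}=\pi(s\cdot n)$, and $\Theta(n)=\chi_l(n)^{-1}\pi(n)$ for $n\in N(l)$. The group $L$ is implemented on $\cH$ by a projective representation, also written $\Theta$. It commutes with $\Theta(\exp X_w)$, because the commutators would otherwise define a non-trivial continuous homomorphism $L\to\R$.

Let $\cK$ be the Fr\'echet space of operators on $\cH$ with Schwartz kernel. For $F,F'$ in a bounded subset of $\cK$,
\begin{equation}\label{decay}
\|F\,\pi(n)\Theta(\exp X_w)\,F'\|\lesssim e^{-\rho(w)}\qquad(n\in N,\ w\in W).
\end{equation}
Indeed, up to a phase and the factor $\prod e^{-\alpha_i(w)/2}$, the middle operator is a substitution $x_i\mapsto e^{-\alpha_i(w)}x_i+q_i(x_{i+1},\dots,x_d)$. It suffices to integrate successively in $x_1,\dots,x_d$, using
\[
\int_\R \frac{e^{-\alpha/2}\,dx}{(1+x^2)(1+(e^{-\alpha}x+q)^2)}\lesssim e^{-|\alpha|/2}.
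\]
The operator $\Delta_w=\Theta(\exp D_w)$ is a diagonal dilation. For the normalised standard Gaussian $\gamma$ we therefore have
\begin{equation}\label{gauss}
\langle\Delta_w\gamma,\gamma\rangle=\prod_i(\cosh\alpha_i(w))^{-1/2}\ge e^{-\rho(w)}.
\end{equation}

For $y\in W'$ and $a=w+a'$, define $n(y,a)\in N$ and $\Theta(y,a)$ by
\[
c(y)^{-1}c(a)c(y-a')=n(y,a)\exp X_w,\qquad \Theta(y,a)=\pi(n(y,a))\,\Theta(\exp X_w).
\]
This operator commutes with $\Theta(L)$. The elements of $\s$ which lie over $W$ and are annihilated by $D_W$ form a nilpotent subalgebra. Computing in it, we see that $n(y,a)$ is fixed by $\exp D_W$ and is polynomial in $w$, with coefficients smooth in $(y,a')$. Also, $\ad X_w-D_w$ is nilpotent. Hence
\begin{equation}\label{poly}
\Theta(y,a)=\Delta_w\,\Theta_0(y,a),
\end{equation}
where the unitary operator $\Theta_0$, its inverse and their $y$-derivatives grow at most polynomially in $w$ on $\cH^\infty$, locally uniformly in $(y,a')$.

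\subsection{Retracts}

For $h\in\widetilde G$ put $\pi_h(n)=\pi(h^{-1}nh)$, and let $\ker\Omega\subset L^1(N)$ be the intersection of the kernels of the $\pi_h$. A \emph{field} is a smooth compactly supported map $F:C\times W'\to\cK$ such that $F(kk',y)=\Theta(k')^{-1}F(k,y)\Theta(k')$ for $k'\in L$. A proper invariant ideal is called $\widetilde G$-prime if it contains one of two invariant ideals whenever it contains their product.

\begin{theorem}[{\cite[Sections 3 and 5]{LLM}}]\label{retract}
\begin{enumerate}
\item For every field $F$ there is $f\in\cS(N)$ with $\pi_{kc(y)}(f)=F(k,y)$ for all $k,y$. On fields supported in a fixed compact set, $f$ can be chosen to depend linearly and continuously on $F$.
\item Every closed $\widetilde G$-prime ideal of $L^1(N)$ equals $\ker\Omega$ for some $\widetilde G$-orbit $\Omega$.
\end{enumerate}
\end{theorem}

The hypothesis of \cite{LLM}, that all orbits are locally closed, is Lemma~\ref{orbits}. Part (1) is formulated there for kernel functions in the Vergne realisations, and the passage to our form is as follows. By Howe's theorem \cite{Ho}, the map $\pi:\cS(N)\to\cK$ has a continuous linear section. So, locally on $\Omega/N$, we can write $F(k,y)=\pi_{kc(y)}(f_{k,y})$ with a smooth family of Schwartz functions. The kernels of the $f_{k,y}$ in the Vergne realisations form an adapted field in the sense of \cite{LLM}. We apply the retract to it, and use translates and a partition of unity as in \cite[5.1]{LLM}.

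Let $\cC$ be the space of all $f\in\cS(N)$ whose transform is a field, that is, has compact support in $y$. It is a $\widetilde G$-invariant ideal of $\cS(N)$.

Let $I$ be a closed prime ideal of $L^1(G)$. Then $I_N=\{f\in L^1(N);\ f*L^1(G)\subset I\}$ is $G$-prime. Hence $\bigcap_{k\in T}k\cdot I_N$ is $\widetilde G$-prime and equals some $\ker\Omega$. We call $\Omega$ \emph{the orbit of $I$}; it is unique because distinct locally closed orbits have distinct closures. Since $\cC$ is $T$-invariant and not contained in $\ker\Omega$, we have
\begin{equation}\label{orbitI}
\ker\Omega\subset I_N,\qquad \cC\not\subset I_N .
\end{equation}

\subsection{Corners}\label{corners}

We use the following standard facts. Let $p$ be an idempotent multiplier of a Banach algebra $\cL$ with bounded approximate identity, and let $\cB=p\cL p$. Then $I\mapsto I\cap\cB$ is a bijection from the closed prime ideals of $\cL$ not containing $\cB$ onto the closed prime ideals of $\cB$. Its inverse is $J\mapsto\{f;\ p\cL f\cL p\subset J\}$. Primitive ideals correspond to primitive ideals, through $E\mapsto pE$ on simple modules.

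\section{The main theorem}

Let $L^1_c\subset L^1(G)$ be the dense subalgebra of functions whose support has relatively compact image in $A$. For $\lambda\in A^*$, multiplication by $e^\lambda$ is an automorphism of $L^1_c$.

\begin{definition}
For $P\in\mathrm{Prim}^*(G)$, let $A_P\subset A$ be the annihilator of the subspace
\[
\{\eta\in A^*;\ e^{is\eta}P=P\text{ for all }s\in\R\}.
\]
For $\lambda\in A_P^*$, extended in any way to $A$, put $P_\lambda=\{f\in L^1_c;\ e^\lambda f\in P\}$.
\end{definition}

The extension plays no role. Indeed, if $\eta$ vanishes on $A_P$ and $f\in P\cap L^1_c$, then the entire function $s\mapsto e^{s\eta}f+P$ vanishes on $i\R$, hence everywhere.

\begin{theorem}\label{main}
Let $G$ be a connected, simply connected, amenable Lie group. Let $P\in\mathrm{Prim}^*(G)$, and let $W$ and $\rho$ be attached to the orbit of $P$. Then $A_P\subset W$. For every $\lambda$ in the polytope
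\[
\mathcal Z_P=\{\lambda\in A_P^*;\ |\lambda(w)|\le\rho(w)\text{ for all }w\in A_P\}
\]
there is exactly one primitive ideal $I(P,\lambda)$ of $L^1(G)$ with $I(P,\lambda)\cap L^1_c=P_\lambda$. We have $I(P,0)=P$, and the map
\[
(P,\lambda)\mapsto I(P,\lambda),\qquad P\in\mathrm{Prim}^*(G),\ \lambda\in\mathcal Z_P,
\]
is a bijection onto the set of all primitive ideals of $L^1(G)$.
\end{theorem}

\begin{remarks}
a) The theorem covers every connected amenable Lie group. Such a group is $G/G_0$ with $G_0$ discrete and central. The kernel of $L^1(G)\to L^1(G/G_0)$ is the closed span of the $f-\delta_g*f$ with $g\in G_0$ and $f\in L^1_c$. Since $\delta_g$ is a scalar of modulus one modulo $P$, the ideal $I(P,\lambda)$ contains this kernel if and only if $P$ does and $\lambda$ vanishes on $G_0$.

b) The proof computes $A_P$ as the span of the projection to $W$ of the group $Z$ of Subsection~\ref{idealsB}. For non-exponential groups this has an arithmetic character. Let $\mathfrak g$ be spanned by $e_1,e_2,X,Y,H$ and $\C^2$, with
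\[
[e_1,e_2]=[X,Y]=H,\qquad [e_1,X]=X,\qquad [e_1,Y]=-Y,
\]
and with $e_j$ rotating the $j$-th factor of $\C^2$ at unit speed. Let $l$ be non-zero on both factors, with $l(H)=\theta\ne0$. Then $W=\R^2$, $\rho(w)=|w_1|/2$, and $Z$ projects onto $\{w\in2\pi\mathbb Z^2;\ \theta w\in\mathbb Z^2\}$. Hence $\mathcal Z_P$ is a segment if $2\pi\theta$ is rational, and a point otherwise.
\end{remarks}

\section{Proof of the main theorem}

\subsection{Kernel functions}\label{kernels}

Fix an orbit $\Omega$ and a representation $\tau:K\to U(m)$, extended trivially to $T$. Let $J_\Omega$ be the closed ideal of $L^1(G)$ generated by $\ker\Omega$. It is invariant under $T$ and under multiplication by bounded functions on $A$. Put
\[
\cL=(L^1(G)/J_\Omega)\otimes M_m(\C),\qquad e=\int_K\delta_k\otimes\tau(k)\,dk .
\]
We identify the ideals of $\cL$ with the ideals of $L^1(G)$ containing $J_\Omega$. The map $b\mapsto b*e$ identifies the $K$-equivariant matrix valued measures on $R$ with the corner defined by the projection $e$. We transport such measures to $S$ by means of $s\mapsto s\,t(s)$.

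We say that $b$ has \emph{type} $\chi\in\widehat T$ if
\[
b(k^{-1}sk)=\chi(k)\,\tau(k)^{-1}b(s)\tau(k)\qquad(k\in C).
\]
Test functions having a type span a dense subspace of $e\cL e$. Write $\chi(a)$ for $\chi(t(a))$. If $b'$ has type $\chi'$, the convolutions of $R$ and of $S$ are related by
\begin{equation}\label{deform}
b*_Rb'=(\chi'b)*_Sb' .
\end{equation}

Write $b=\int_Ab_a*\delta_{c(a)}\,da$, with $b_a$ defined on $N$. The \emph{kernel} of $b$ is
\[
\kappa_b(y,y';w)=\pi_{c(y)}(b_a)\,\Theta(y,a),\qquad a=w+y-y',\quad y,y'\in W',\ w\in W.
\]
If $b$ has type $\chi$, then $\kappa_b$ determines $b$ modulo $J_\Omega$. Its values then satisfy
\begin{equation}\label{cov}
\Theta_\tau(k)\,\kappa\,\Theta_\tau(k)^{-1}=\chi(k)\,\kappa\quad(k\in L),\qquad\text{where }\Theta_\tau=\Theta\otimes\tau .
\end{equation}

Let $\theta$ be a unitary representation of $\exp\s(l)$ which is a multiple of $\chi_l$ on $N(l)$. Then $w\mapsto\theta(\exp X_w)$ is a projective representation of $W$, with a smooth multiplier $\omega_0$ independent of $\theta$. The representation of $S$ induced from $ns\mapsto\pi(n)\Theta(s)\otimes\theta(s)$ sends $b$ to the integral operator on $W'$ with kernel $\int\kappa_b(y,y';w)\otimes\theta(\exp X_w)\,dw$. Taking $\theta$ to be induced from $\chi_l$, we obtain
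\begin{equation}\label{comp}
\kappa_{b*_Sb'}(y,y'';w)=\iint\kappa_b(y,y';w')\,\kappa_{b'}(y',y'';w-w')\,\omega_0(w',w-w')\,dy'dw' .
\end{equation}

Conversely, let $\kappa$ be smooth and compactly supported, with values in $\cK\otimes M_m(\C)$ satisfying \eqref{cov}. For each $a=w+a'$,
\begin{equation}\label{field}
F_a(k,y)=\chi(k)^{-1}\tau(k)\,\kappa(y,y-a';w)\,\Theta(y,a)^{-1}\tau(k)^{-1}
\end{equation}
is a matrix of fields. We apply the retract to it and average over $C$. This gives an element $b$ of type $\chi$ with $\kappa_b=\kappa$, depending continuously on $\kappa$. If $\kappa$ is a point mass in the variable $w$, the same construction gives a bounded measure.

\subsection{Construction of a corner}

Let $\psi\in C_c^\infty(W')$ with $\|\psi\|_2=1$. Let $\Pi\in\cK\otimes M_m(\C)$ be the orthogonal projection onto a finite-dimensional irreducible subspace for $\Theta_\tau(L)$. Let $\Gamma$ be the group of those $\chi\in\widehat T$ for which there is a unitary operator $\Pi_\chi$ on the range of $\Pi$ satisfying \eqref{cov}. By Schur's lemma $\Pi_\chi$ is unique up to a scalar, and we take $\Pi_1=\Pi$.

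Put $\Lambda=\Gamma\times W$, written additively. For $x=(\chi,w)\in\Lambda$, let $V(x)$ be the measure of type $\chi$ with kernel
\[
\chi(y)\,\psi(y)\,\overline{\psi(y')}\;\Pi_\chi\,\delta_w .
\]
Its support projects onto a compact subset of $w+W'$. We regard it as a multiplier of $\cL$, and we put
\[
p=V(0),\qquad \cB=p\cL p,\qquad V(\beta)=\int_\Lambda\beta(x)V(x)\,dx\quad(\beta\in C_c^\infty(\Lambda)).
\]
We call $\cB$ a \emph{corner over $\Omega$}.

\begin{proposition}\label{corner}
\begin{enumerate}
\item The multiplier $p$ is a projection. There is a smooth multiplier $\omega$ on $\Lambda$ such that $V(x)V(x')=\omega(x,x')V(x+x')$ and $V(x)^*V(x)=p$.
\item The elements $V(\beta)$ are dense in $\cB$.
\item The group $\widehat\Lambda$ acts on $\cB$ by a strongly continuous group of isometric automorphisms $\vartheta_\xi$, with $\vartheta_\xi V(\beta)=V(\xi\beta)$.
\item There is $M$ such that $\|V(\chi,w)\|\lesssim(1+|\chi|+|w|)^Me^{\rho(w)}$.
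\end{enumerate}
\end{proposition}

\begin{proof}
(1) Multiplication by $\chi'$ multiplies a kernel by $\chi'(w+y-y')$. So \eqref{deform} and \eqref{comp} give the product formula, with
\[
\omega\big((\chi,w),(\chi',w')\big)\,\Pi_{\chi\chi'}=\chi'(w)\,\omega_0(w,w')\,\Pi_\chi\Pi_{\chi'} .
\]
The same computation for adjoints gives the rest.

(2) Let $b$ be a test function of type $\chi$. The kernel of $pbp$ is $\chi(y)\psi(y)\overline{\psi(y')}$ times
\[
\iint\overline{\chi(y_1)\psi(y_1)}\;\Pi\,\kappa_b(y_1,y_2;w)\,\Pi\;\psi(y_2)\,dy_1dy_2 .
\]
By \eqref{cov} and Schur's lemma, this vanishes if $\chi\notin\Gamma$. If $\chi\in\Gamma$, it equals $\beta(w)\Pi_\chi$ with $\beta\in C_c^\infty(W)$.

(3) The torus $T$, and multiplication by the characters of $A$ trivial on $W'$, act isometrically on $\cL$ and fix $p$. By (2), their action on $\cB$ factors through $\widehat\Gamma\times\widehat W$.

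(4) Use a finite partition of unity on $C/L$ and local sections of $C\to C/L$. By \eqref{poly}, each entry of the corresponding pieces of \eqref{field} is a sum of a bounded number of terms $|u\rangle\langle u'|\,\Delta_w^{-1}$. Here $u$ and $u'$ are smooth compactly supported $\cH^\infty$-valued functions on the chart, with seminorms polynomial in $(\chi,w)$. We have
\[
|u\rangle\langle u'|\,\Delta_w^{-1}=\langle\Delta_w\gamma,\gamma\rangle^{-1}\;\big(|u\rangle\langle\gamma|\big)\;\Delta_w\big(|\gamma\rangle\langle u'|\big)\Delta_w^{-1}.
\]
By Theorem~\ref{retract}, the two fields in parentheses have retracts $f$ and $f'$ of polynomially bounded $L^1$-norm. The automorphism $\exp D_w$ commutes with $C$ and with the $c(y)$, and it acts isometrically on $L^1(N)$. It therefore transforms $f'$ into a function $f''$ of the same norm, whose field is conjugated by $\Delta_w$. So the term under consideration is the field of $\langle\Delta_w\gamma,\gamma\rangle^{-1}f*f''$. Now use \eqref{gauss}, and integrate over the compact set of relevant $a'$.
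\end{proof}

In particular, $\cB$ has a bounded approximate identity, $V$ is strongly continuous on $\cB$, and closed ideals of $\cB$ are stable under the $V(x)$.

\subsection{Every prime ideal has a corner}

\begin{lemma}\label{exists}
Let $I$ be a closed prime ideal of $L^1(G)$ with orbit $\Omega$. Then $J_\Omega\subset I$, and there is a corner $\cB$ over $\Omega$ with $\cB\not\subset I$.
\end{lemma}

\begin{proof}
By \eqref{orbitI}, $I$ contains $J_\Omega$ but not the closed ideal $J'$ generated by $\cC$. By the Peter--Weyl theorem we can choose $\tau$ with $e\cL\not\subset I$. As $I$ is prime, $eJ'e\not\subset I$. Hence some $b\notin I$ has a type $\chi$ and a smooth compactly supported kernel.

Take the Laplacian of an $L$-invariant inner product on $\n$. Its image under $d\pi$ has finite-dimensional $\Theta(L)$-invariant eigenspaces, and the eigenfunction expansions converge in $\cH^\infty$. So $\kappa_b$ is a limit of finite sums of kernels $\psi_1(y)\,\Pi\,\kappa'(y';w)$, with $\|\psi_1\|_2=1$, with $\Pi$ as above, and with $\kappa'$ satisfying \eqref{cov}. By the continuity in Subsection~\ref{kernels}, we may assume that $\kappa_b$ is a single kernel of this form. For $\psi=\overline\chi\psi_1$, formulas \eqref{deform} and \eqref{comp} give $pb=b$. Thus $p\cL\not\subset I$, and $p\cL p\not\subset I$ by primeness.
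\end{proof}

\subsection{The ideals of a corner}\label{idealsB}

Let $\varepsilon(x,x')=\omega(x,x')/\omega(x',x)$, which is a bicharacter, and put
\[
Z=\{z\in\Lambda;\ \varepsilon(z,\cdot)=1\}.
\]
Let $A_Z$ be the linear span of the projection of $Z$ to $W$. Conjugation by $V(x)$ is the automorphism $\vartheta_{\varepsilon(x,\cdot)}$, and the characters $\varepsilon(x,\cdot)$ are dense in $Z^\perp$. Hence the $V(z)$, $z\in Z$, are central, and \emph{every closed ideal of $\cB$ is invariant under $\vartheta(Z^\perp)$}.

A \emph{central character} is a continuous map $\zeta:Z\to\C^\times$ with $\zeta(z)\zeta(z')=\omega(z,z')\zeta(z+z')$. Unitary ones exist, since $\omega$ is symmetric on $Z$. Let $J_\zeta$ be the closed span of the sets $(V(z)-\zeta(z))\cB$, and put $Q_\zeta=\cB/J_\zeta$.

Let $\cD_\zeta$ be the space of smooth functions $u$ on $\Lambda$, compactly supported modulo $Z$, such that $u(x+z)=\omega(x,z)\zeta(z)^{-1}u(x)$. These are the test sections of a line bundle on $\Lambda/Z$, and they form an algebra under twisted convolution. The formula
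\[
j(u)=\int_{\Lambda/Z}u(x)V(x)\,dx
\]
defines a homomorphism $\cD_\zeta\to Q_\zeta$ with dense range. Indeed, the class of $V(\beta)$ is $j(u)$ for $u(x)=\int_Z\beta(x+z)\omega(x,z)^{-1}\zeta(z)\,dz$, and every $u$ arises in this way.

\begin{lemma}\label{simple}
Suppose that $Q_\zeta\ne0$.
\begin{enumerate}
\item For every test section $v$ of the dual bundle there is a continuous functional $\ell_v$ on $Q_\zeta$ with $\ell_v(j(u))=\int_{\Lambda/Z}uv$. These functionals separate the points of $Q_\zeta$.
\item The ideal $J_\zeta$ is maximal among the proper closed ideals of $\cB$, and it is primitive.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\varphi\in C_c^\infty(\Lambda/Z)$, multiplication by $\varphi$ on $\cD_\zeta$ corresponds to the bounded operator $M_\varphi=\int_{Z^\perp}\widehat\varphi(\xi)\vartheta_\xi\,d\xi$ on $Q_\zeta$. An operator on $\cD_\zeta$ with smooth compactly supported kernel $k$ can be written as
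\[
\int_{\Lambda/Z}V(x)M_{\varphi_x}\,dx,\qquad \varphi_x(x')=k(x+x',x')/\omega(x,x').
\]
It therefore induces a bounded operator on $Q_\zeta$, which depends continuously on $k$ and preserves every closed ideal.

Apply this to the rank one operators $u'\mapsto(\int u'v)\,u$. By density of $j(\cD_\zeta)$, the induced operators have the form $f\mapsto\ell_v(f)\,j(u)$, with $\ell_v$ continuous and independent of $u$.

Let $0\ne f\in Q_\zeta$. The operators $V(\beta)M_\varphi$ have smooth compactly supported kernels. They converge boundedly and strongly to the identity when $\beta$ runs through an approximate identity and $\varphi$ is positive definite and tends to $1$. So one of them does not annihilate $f$. Finite rank kernels are dense, so $\ell_v(f)\ne0$ for some $v$. This proves (1). A closed ideal containing $f$ contains $\ell_v(f)j(u)$ for every $u$, and is thus all of $Q_\zeta$.

It remains to show that $Q_\zeta$ is not radical. Extend $\log|\zeta|$ to a continuous homomorphism $\lambda:\Lambda\to\R$, and put $\zeta_0=\zeta/|\zeta|$. Multiplication by $e^\lambda$ is an isomorphism of $\cD_\zeta$ onto the $*$-algebra $\cD_{\zeta_0}$. Take $0\neq h=h^*\in\cD_{\zeta_0}$, and put $u=e^{-\lambda}h$ and $v=e^\lambda\overline h$. Then
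\[
\ell_v\big(j(u)^{2n+1}\big)=\|h^{*(n+1)}\|^2_{L^2(\Lambda/Z)}.
\]
Convolution by $h$ is self-adjoint and $h*h\ne0$, so the right hand side decays at most geometrically. Thus $j(u)$ has positive spectral radius, and $Q_\zeta$ has a simple module. The annihilator of this module is a proper closed ideal, hence zero.
\end{proof}

If $Q_\zeta\neq0$, we denote by $I_\zeta$ the primitive ideal of $L^1(G)$ which corresponds to $J_\zeta$ by Subsection~\ref{corners}.

\subsection{The central characters that occur}

Let $\sigma_0$ be the restriction to $G$ of $\operatorname{ind}_N^{\widetilde G}\pi$. It annihilates $J_\Omega$, and $\sigma_0(p)\ne0$. For $f\in L^1(N)$ we have $\|\sigma_0(f)\|\le\sup_h\|\pi_h(f)\|$.

The closure of $\sigma_0(\cB)$ is a non-zero quotient of the twisted group $C^*$-algebra $C^*(\Lambda,\omega)$. The class of $\sigma_0$ is invariant under $T$ and under $\widehat A$. Hence the kernel of the quotient map is invariant under the dual action, and so it is zero. A representation of a corner of a $C^*$-algebra can be induced to the whole algebra. Every $\omega$-representation $\nu$ of $\Lambda$ is therefore the $p$-corner of a unitary representation $\sigma_\nu$ of $G$. This representation is weakly contained in $\sigma_0$, and it is irreducible if $\nu$ is. In particular,
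\begin{equation}\label{unitary}
Q_\zeta\ne0\quad\text{and}\quad I_\zeta\in\mathrm{Prim}^*(G)\qquad\text{for every unitary }\zeta .
\end{equation}

\begin{lemma}\label{range}
We have $Q_\zeta\ne0$ if and only if $|\zeta(\chi,w)|=e^{\lambda(w)}$ on $Z$ for some $\lambda\in A_Z^*$ with $|\lambda|\le\rho$ on $A_Z$.
\end{lemma}

\begin{proof}
Let $Q_\zeta\neq0$. Then $|\zeta(z)|^n\le\|V(nz)\|$ for all $n\in\mathbb Z$. Proposition~\ref{corner}(4) gives $\big|\log|\zeta(\chi,w)|\big|\le\rho(w)$. So $\log|\zeta|$ factors through a Lipschitz homomorphism on the projection of $Z$ to $W$. This extends linearly to $A_Z$, and the inequality persists by homogeneity and continuity.

Conversely, let $\zeta=e^\lambda\zeta_0$ with $\zeta_0$ unitary and $|\lambda|\le\rho$ on $A_Z$. Extend $\lambda$ to $A$ so that it vanishes on $W'$. Let $\nu$ be the regular representation on the $L^2$-completion of $\cD_{\zeta_0}$, let $\sigma=\sigma_\nu$, and take $0\ne u\in\cD_{\zeta_0}$. We claim that
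\begin{equation}\label{phi}
\Phi_\lambda(f)=\int_Ge^{\lambda(g)}\,\big\langle(\sigma(g)\otimes f(g))u,u\big\rangle\,dg
\end{equation}
is a bounded functional on $\cL$. Write $w(g)$ for the $W$-component of the image of $g$ in $A$. Since $u=\sigma(p)u$, we have to examine $\sigma(p\delta_gp)$, where a constant matrix factor is understood.

First, $\vartheta_\xi$ multiplies $p\delta_gp$ by $\xi(w(g))$ for $\xi\in\widehat W$. If $\xi$ is trivial on $A_Z$, then $\vartheta_\xi$ is implemented in $\nu$ by multiplication by $\xi$. Hence $\sigma(p\delta_gp)$ shifts supports in $W/A_Z$ by $w(g)$. The coefficient in \eqref{phi} thus vanishes unless $w(g)$ lies within a fixed distance of $A_Z$. For such $g$ we have $|\lambda(g)|\le\rho(w(g))+O(1)$.

Second, $p=p^*$ is an integral, over a compact set of parameters, of measures $f'*\delta_{g'}$ whose factors $f'$ have fields in a bounded set. So it suffices to estimate $\sigma_0(f_1*\delta_g*f_2)$ for two such functions. Its norm is at most
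\[
\sup_{h=kc(y)}\|\pi_h(f_1)\,\pi_{g^{-1}h}(f_2)\| .
\]
Write $g^{-1}h=k'c(y')\,n\exp X_{-w(g)}$ with $n\in N$. Then $\pi_{g^{-1}h}$ is the conjugate of $\pi_{k'c(y')}$ by $\pi(n)\Theta(\exp X_{-w(g)})$. By \eqref{decay}, the supremum is $O(e^{-\rho(w(g))})$. The claim follows.

Finally, $\Phi_\lambda(V(\beta))=\langle\nu(e^\lambda\beta)u,u\rangle$. So $\Phi_\lambda$ is non-zero on $\cB$ and vanishes on $J_\zeta$.
\end{proof}

\subsection{End of the proof}

Let $I$ be a primitive ideal or an element of $\mathrm{Prim}^*(G)$. It is closed and prime, so it has a corner $\cB$ by Lemma~\ref{exists}. The algebra $\cB$ acts irreducibly on the range of $p$ in the corresponding module. By Schur's lemma the $V(z)$ act by scalars $\zeta(z)$, and $\zeta$ is unitary in the second case. Lemma~\ref{simple} gives $I\cap\cB=J_\zeta$, that is, $I=I_\zeta$. In particular, every element of $\mathrm{Prim}^*(G)$ is primitive.

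\medskip\noindent\emph{The space $A_P$.}
Let $P=I_{\zeta_0}$ with $\zeta_0$ unitary. Suppose first that $\eta\in A^*$ vanishes on $W$. Let $q$ be the measure of trivial type with kernel $e^{i\eta(y)}\psi(y)\overline{\psi(y')}\,\Pi\,\delta_0$. Then $q^*q=p$, and $e^{i\eta}b=qbq^*$ for $b\in\cB$. So the prime ideals $P$ and $e^{-i\eta}P$ have the same intersection with $\cB$, and they coincide. If instead $\eta$ vanishes on $W'$, then $e^{i\eta}P=I_{\zeta_0e^{-i\eta}}$. Together, the two cases give
\[
A_P=A_Z\subset W .
\]

\noindent\emph{The intersection with $L^1_c$.}
Let $\zeta=e^\lambda\zeta_0$ with $\lambda\in\mathcal Z_P$, extended so as to vanish on $W'$. Multiplication by $e^\lambda$ fixes $p$. For $b=V(\beta)$, the functionals of Lemma~\ref{simple} for $\zeta$ and for $\zeta_0$ satisfy
\[
\ell^{\zeta}_v(b)=\ell^{\zeta_0}_{e^{-\lambda}v}(e^\lambda b).
\]
By approximation with supports over a fixed compact subset of $A$, this holds for all $b\in p(L^1_c\otimes M_m(\C))p$. For such $b$, we conclude that $b\in J_\zeta$ if and only if $e^\lambda b\in J_{\zeta_0}$. Apply this to $b=pf_1ff_2p$, with $f,f_1,f_2$ compactly supported over $A$. We obtain
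\[
I_\zeta\cap L^1_c=P_\lambda .
\]
Any primitive ideal $I'$ with $I'\cap L^1_c=P_\lambda$ contains $J_\Omega$ and the elements $(V(z)-\zeta(z))V(\beta)$, and it does not contain $\cB$. Hence $I'=I_\zeta$. This proves the existence and uniqueness of $I(P,\lambda)$, and that $I(P,0)=P$.

\medskip\noindent\emph{Bijectivity.}
Every primitive ideal is some $I_\zeta$. By Lemma~\ref{range} and \eqref{unitary}, it is therefore some $I(P,\lambda)$.

Suppose that $I(P,\lambda)=I(P',\lambda')$. Then $P'\cap L^1_c=e^\mu(P\cap L^1_c)$, where $\mu=\lambda'-\lambda$ for some extensions to $A$. We may change $\mu$ by a functional vanishing on $W$, so we assume that $\mu$ vanishes on $W'$. Then $P'$ contains $J_\Omega$, does not contain $\cB$, and contains all the elements $(e^{\mu(z)}V(z)-\zeta_0(z))V(\beta)$. But $V(z)$ is unitary in a representation with kernel $P'$. Hence $\mu=0$ on $A_Z=A_P$. It follows that $P'\cap L^1_c=P\cap L^1_c$, so $P'=P$ and $\lambda'=\lambda$. \qed

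\section{Prime ideals in $L^1(G)$}

\subsection{When prime ideals are primitive}

\begin{theorem}\label{prime}
For a connected, simply connected, amenable Lie group $G$, the following are equivalent.
\begin{enumerate}
\item Every closed prime ideal of $L^1(G)$ is primitive.
\item Every closed prime ideal of $L^1(G)$ belongs to $\mathrm{Prim}^*(G)$.
\item Every primitive ideal of $L^1(G)$ belongs to $\mathrm{Prim}^*(G)$.
\item For every $P\in\mathrm{Prim}^*(G)$, the function $\rho$ vanishes on $A_P$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{main} shows that (2) implies (1) and (3). It also shows that (3) implies (4), because $\frac12\alpha_i|_{A_P}\in\mathcal Z_P$ for every $i$.

Assume (4), and let $I$ be a closed prime ideal with corner $\cB$. By \eqref{unitary}, $A_Z=A_P$ for some $P$ with the same corner, so $\rho$ vanishes on $A_Z$. For $z\in Z$, the element $U=V(z)$ is a central multiplier of the prime algebra $\cB/(I\cap\cB)$. By Proposition~\ref{corner}(4), $\|U^n\|=O(|n|^M)$ as $|n|\to\infty$. So smooth functions on the circle operate on $U$. If the spectrum of $U$ had two points, we would get two non-zero central multipliers with product zero, which is impossible in a prime algebra. The spectrum is thus a single point $\zeta(z)$ of modulus one. By the Gelfand--Hille theorem $U-\zeta(z)$ is nilpotent, and hence zero. Therefore $J_\zeta\subset I$. Lemma~\ref{simple} and \eqref{unitary} give $I=I_\zeta\in\mathrm{Prim}^*(G)$, which is (2).

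Finally, suppose that (4) fails at $P=I_{\zeta_0}$. Take $0\ne\lambda\in\mathcal Z_P$, extended so as to vanish on $W'$, and put
\[
P(s)=I_{e^{s\lambda}\zeta_0}\quad(s\in i\R),\qquad I=\bigcap_{s\in i\R}P(s).
\]
By the proof of Lemma~\ref{range}, the functionals $\Phi_{s\lambda}$ of \eqref{phi} are uniformly bounded and holomorphic on the strip $|\mathrm{Re}\,s|<1$. By Lemma~\ref{simple}, a closed ideal $I_1\supset J_\Omega$ lies in $P(s)$ if and only if $\Phi_{s\lambda}(I_1)=0$. Consequently,
\begin{equation}\label{analytic}
\{s\in i\R;\ I_1\subset P(s)\}\quad\text{is either discrete or all of }i\R .
\end{equation}
Since each $P(s)$ is prime, it follows that $I$ is prime. If $\lambda(z)\neq0$, then $V(z)$ is not a scalar modulo $I$, so $I$ is not primitive. Thus (1) fails.
\end{proof}

\subsection{Irreducible representations on Banach spaces}

Recall that $G$ is \emph{symmetric} if the self-adjoint elements of $L^1(G)$ have real spectrum. It is \emph{$*$-regular} if, for every closed set $E\subset\widehat G$ and every $\sigma\notin E$, some $f\in L^1(G)$ is annihilated by $E$ but not by $\sigma$; see \cite{Bo}.

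\begin{corollary}
Let $G$ be either a connected locally compact group of polynomial growth, or a connected, simply connected Lie group which is symmetric or $*$-regular. Then every closed prime ideal of $L^1(G)$ is the kernel of an irreducible unitary representation. In particular, every bounded, strongly continuous, topologically irreducible representation of $G$ on a Banach space has the same kernel in $L^1(G)$ as some irreducible unitary representation.
\end{corollary}

\begin{proof}
The kernel of a topologically irreducible representation is closed and prime, so only the first assertion needs proof.

Let $G$ have polynomial growth and let $I$ be a closed prime ideal. The Haar measures $\mu$ of the compact normal subgroups with Lie quotient are central idempotents, and the union of the ideals $\mu*L^1(G)$ is dense. So one of these ideals is not contained in $I$, and then $(\delta_e-\mu)*L^1(G)\subset I$. We may thus assume that $G$ is a Lie group. Pulling $I$ back to the universal cover, we may also assume that $G$ is simply connected. Polynomial growth means that all roots are imaginary \cite{Gu}. Hence $G$ is amenable and $\rho=0$, and Theorem~\ref{prime} applies.

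Symmetric groups are amenable \cite{SW}, and their simple modules are unitarisable \cite{Le}. They therefore satisfy condition (3) of Theorem~\ref{prime}.

A $*$-regular group is amenable, since its regular representation is faithful on $L^1(G)$. Suppose that it violates condition (4), and keep the notation of the preceding proof. Let $\sigma_s$ be an irreducible representation of the form $\sigma_\nu$ with kernel $P(s)$. Choose $z\in Z$ with $\lambda(z)\neq0$, choose $s'\in i\R$ with $e^{s'\lambda(z)}=-1$, and let $\epsilon>0$ be small. A continuous function of the central unitary $V(z)$ separates $\sigma_{s'}$ from the set $\{\sigma_s;\ s\in i[0,\epsilon]\}$. So $\sigma_{s'}$ is not in the closure of this set. But \eqref{analytic} gives $\bigcap_{s\in i[0,\epsilon]}P(s)\subset P(s')$, which contradicts $*$-regularity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} L. Auslander and L. Green, $G$-induced flows, Amer. J. Math. 88 (1966), 43--60.

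\bibitem{Bo} J. Boidol, Connected groups with polynomially induced dual, J. Reine Angew. Math. 331 (1982), 32--46.

\bibitem{Gr} P. Green, The local structure of twisted covariance algebras, Acta Math. 140 (1978), 191--250.

\bibitem{Gu} Y. Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, Bull. Soc. Math. France 101 (1973), 333--379.

\bibitem{Ho} R. Howe, On a connection between nilpotent groups and oscillatory integrals associated to singularities, Pacific J. Math. 73 (1977), 329--363.

\bibitem{LaM} R. Lahiani and C. Molitor-Braun, Compact actions, retract theory and prime ideals, Illinois J. Math. 55 (2011).

\bibitem{Le} H. Leptin, Ideal theory in group algebras of locally compact groups, Invent. Math. 31 (1976), 259--278.

\bibitem{LLM} Y.-F. Lin, J. Ludwig and C. Molitor-Braun, A retract theorem for nilpotent Lie groups, arXiv preprint, October 2016.

\bibitem{Lu} J. Ludwig, On primary ideals in the group algebra of a nilpotent Lie group, Math. Ann. 262 (1983), 287--304.

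\bibitem{LuM} J. Ludwig and C. Molitor-Braun, Repr\'esentations irr\'eductibles born\'ees des groupes de Lie exponentiels, Canad. J. Math. 53 (2001), 944--978.

\bibitem{Po1} D. Poguntke, Algebraically irreducible representations of $L^1$-algebras of exponential Lie groups, Duke Math. J. 50 (1983), 1077--1106.

\bibitem{Po2} D. Poguntke, \"Uber das Synthese-Problem f\"ur nilpotente Liesche Gruppen, Math. Ann. 269 (1984), 431--467.

\bibitem{Pu} L. Pukanszky, The primitive ideal space of solvable Lie groups, Invent. Math. 22 (1973), 75--118.

\bibitem{SW} E. Samei and M. Wiersma, Quasi-Hermitian locally compact groups are amenable, arXiv:1805.07908.

\bibitem{Un} O. Ungermann, $L^1$-determined ideals in group algebras of exponential Lie groups, arXiv:1202.4960.

\end{thebibliography}

\end{document}
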